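\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{An application of Mazur's swindle to the quasisymmetric\\ classification of $L_p$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $L_p$ and $\ell_p$ are quasisymmetrically homeomorphic to Hilbert space for every $1\le p\le 2$. It follows that for $p,q\in[1,\infty)$ the spaces $L_p$ and $L_q$ are quasisymmetrically equivalent if and only if $p=q$ or $p,q\le 2$.
\end{abstract}

Naor~\cite{Naor} used metric cotype to decide when $L_p$ embeds quasisymmetrically into $L_q$. The problem behind his note, which is due to V\"ais\"al\"a, concerns homeomorphisms. For $p,q\le2$ there are embeddings in both directions, so this range was left open. We settle it here by constructing the homeomorphisms.

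Two metric spaces $X$ and $Y$ are \emph{quasisymmetrically equivalent} if there are a bijection $F:X\to Y$ and an increasing function $\eta:(0,\infty)\to(0,\infty)$, tending to $0$ at $0$, such that for all distinct $x,y,z\in X$,
$$
\frac{d_Y(F(x),F(y))}{d_Y(F(x),F(z))}\le\eta\left(\frac{d_X(x,y)}{d_X(x,z)}\right).
$$
This is an equivalence relation; see~\cite{Hei} for background.

V\"ais\"al\"a asked when $L_p$ and $L_q$ are quasisymmetrically equivalent~\cite[8.3.3]{Vai}. Johnson, Lindenstrauss and Schechtman~\cite{JLS} record his question for $\ell_p$ and $\ell_q$, and ask more generally whether $\ell_p$ is determined by its quasisymmetric structure. Naor's theorem, which rests on~\cite{MN08}, separates two different exponents if one of them exceeds $2$. The sharp metric cotype inequality has since been proved for further targets~\cite{EMN,CWX}. However, no obstruction to embeddings can separate $L_p$ from $L_2$ when $p<2$, since $L_2$ is a subspace of $L_p$ and $(L_p,\|x-y\|^{p/2})$ is isometric to a subset of $L_2$~\cite{Sch}.

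\begin{theorem}\label{thm:main}
Let $1\le p\le 2$ and let $X$ be a separable infinite dimensional real $L_p(\mu)$ space. Then $X$ is quasisymmetrically equivalent to $\ell_2$. One can take $\eta(t)=C\max\{t^\beta,t^{1/\beta}\}$, where $C,\beta>0$ depend only on $p$.
\end{theorem}

Thus Hilbert space is not determined by its quasisymmetric structure, although it is determined by its uniform structure~\cite{Enf}. The case of $L_1$ shows that quasisymmetric homeomorphisms preserve neither reflexivity, nor the Radon--Nikod\'ym property, nor non-trivial type.

The homeomorphism is built one scale at a time. At each stage $X$, viewed at the current scale, is matched with a conformal deformation of $\ell_2$. Passing to the next scale increases the distortion of this matching from $L$ to some $K\le L^C$. The main step, Proposition~\ref{prop:reduce}, reduces $K$ to $K^{o(1)}$ by a further conformal deformation. To prepare for it we prove quantitative analogues of two classical results on Hilbert manifolds: their classification by homotopy type (see~\cite{Hen}), and the stability theorem of Anderson and Schori~\cite{AS}, from which we borrow the idea of altering only the tail of a sequence. The other borrowed ideas are Klee's shearing trick~\cite{Klee} and B.~Mazur's infinite repetition argument~\cite{Maz}. The essential use of $p\le2$ is through a finite dimensional snowflaking homeomorphism of Romney and Vellis~\cite{RV}.

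\medskip

We fix some notation. Let $H=\ell_2$, let $B$ be its open unit ball and let $S$ be its unit sphere. We identify $H$ with $H\oplus H$ and $H\oplus\R$, the ball $B$ radially with $B\times B$, and $S$ stereographically with $H\cup\{\infty\}$. If $C$ is a ball then $2C$ is the concentric ball of twice the radius. We use three standard facts.
\begin{itemize}
\item There is a Lipschitz retraction $\overline B\to S$, so $S$ has a Lipschitz contraction~\cite{BS}.
\item A $\theta$-H\"older map, $0<\theta\le1$, from a subset of $H$ to $H$ extends to $H$ with the same constant~\cite{Min}.
\item The Mazur map $x\mapsto |x|^{p/2-1}x$ from $L_p(\mu;\R^d)$ to $L_2(\mu;\R^d)$ and its inverse are H\"older on bounded sets~\cite[Chapter 9]{BL}.
\end{itemize}

We work with separable length spaces, whose components may be at infinite distance. If $W$ is such a space and $w$ is a positive continuous function on it, then $W_w$ is $W$ with its length element divided by $w$. For a constant $\lambda$ we write $\lambda W=W_{1/\lambda}$. The warped product $\Theta\times_\lambda V$ has length element $(d\ell_\Theta^2+\lambda^2d\ell_V^2)^{1/2}$, where $\lambda$ is a function on $\Theta$. A \emph{weight} on a Banach space $X$ is a $1$-Lipschitz function $s:X\to[0,\infty)$ which vanishes exactly at $0$. We then write $X_s$ for the complete space $(X\setminus\{0\})_s$.

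Put $\bar d=\min\{d,1\}$. A map $f$ is \emph{controlled}, with constant $L\ge2$ and exponent $\theta\in(0,1]$, if
$$
\bar d(f(x),f(y))\le L\,\bar d(x,y)^\theta .
$$
Up to a power of $L$, it suffices to check this on balls of radius $1/L$. On a length space, a controlled map is Lipschitz for large distances, and it is Lipschitz if $\theta=1$. From now on \emph{embeddings} and \emph{homeomorphisms} are controlled and have controlled inverses, and \emph{homotopies} are controlled. An embedding is \emph{open} if its image is open. An \emph{equivalence} is a homotopy equivalence whose maps and homotopies are controlled. The adjective \emph{Lipschitz} means that all the exponents equal $1$.

Statements about controlled objects are meant quantitatively. If the data have parameters $(L,\theta)$ and all the given radii lie in $[1/L,L]$, then the same holds for the objects produced, with $(L^{C(\theta)},\theta^C)$ in place of $(L,\theta)$. In particular, Lipschitz data give Lipschitz conclusions with polynomial bounds. This will hold because each proof uses a bounded number of compositions, cutoffs and extensions.

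Open embeddings are uniformly open. Namely, suppose that $f$ is an open embedding of a ball $B(x,r)$ of a complete space into a length space. Then its image contains a ball of controlled radius about $f(x)$. Indeed, by completeness the boundary of $f(B(x,r/2))$ lies in the image of the sphere of radius $r/2$, and balls in the target are connected.

A \emph{model} is a complete length space $M$ with an open embedding $\iota_M:M\times B\to H$, called its \emph{chart}. If $M\times B$ or $M\times(-1,1)$ has an open embedding into a model, then $M$ is a model. Two sufficiently close controlled maps into a model are homotopic: join them by segments in the chart and project to $M$. A finite product of spheres of radii at least $1$ is a Lipschitz model with an absolute constant, the chart being its tubular neighborhood.

\begin{lemma}\label{lem:models}
\begin{enumerate}
\item[(a)] Every model has a chart with image in $B$. Hence a countable disjoint union of models with common parameters is a model.
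\item[(b)] For every weight $s$ on $H$, the space $H_s$ is a Lipschitz model with an absolute constant.
\item[(c)] If $\Theta,V$ are Lipschitz models, $\lambda:\Theta\to[1,\infty)$ and $\log\lambda$ is Lipschitz, then $\Theta\times_\lambda V$ is a Lipschitz model.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma:H\to S$ be the Gaussian embedding~\cite{Sch}, so that $\langle\Gamma x,\Gamma y\rangle=e^{-\|x-y\|^2/2}$. It is an isometric immersion with bounded second derivative. If $u$ is close to $\Gamma x_0$, then $x\mapsto\|u-\Gamma x\|^2$ is strongly convex on a ball of fixed radius about $x_0$, and is larger outside this ball than at $x_0$. Its minimizer $\rho(u)$ is therefore a left inverse of $\Gamma$, of exponent $1$, on a uniform neighborhood of $\Gamma(H)$.

Let $\Hy$ be $H\times\R$ with the hyperbolic metric $e^{2r}\|dx\|^2+dr^2$. This metric is left invariant for the group law $(x,r)(x',r')=(x+e^{-r}x',r+r')$. Take a Lipschitz function $\varphi$ which equals $1$ on $[-2,2]$ and vanishes off $[-3,3]$, and put
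$$
G(x,r)=\Big(\Gamma(re_1),\big(\varphi(r-n)\Gamma(e^nx)\big)_{n\in\Z}\Big).
$$
This is a bounded Lipschitz map of $\Hy$ into Hilbert space. On a uniform neighborhood of its image it has a left inverse $\rho_G$ of exponent $1$. It sends $(u_*,(u_n))$ to $(x,r)$, where $r=\langle\rho(u_*),e_1\rangle$ and $x=\sum_n(1-|r-n|)_+e^{-n}\rho(u_n)$. For small $c$ the map
$$
(q,v)\mapsto\big(u,\rho_G(u)^{-1}q\big),\qquad u=G(q)+v,\quad \|v\|<c,
$$
is an open embedding, with inverse $(u,h)\mapsto(q,u-G(q))$, where $q=\rho_G(u)h$. Its second coordinate stays near the identity of $\Hy$. Thus $\Hy$ has a bounded chart.

Part (a) follows because $H\times(-1,1)$ is an open subset of $\Hy$. For (b) use the open embedding $(x,r)\mapsto(x,r-\log s(x))$ of $H_s\times(-1,1)$ into $\Hy$. For (c) use the open embedding
$$
(\vartheta,v,b,b',r)\mapsto\Big(\iota_\Theta(\vartheta,b),\ \iota_V\big(v,b'/\lambda(\vartheta)\big),\ r+\log\lambda(\vartheta)\Big)
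$$
of $(\Theta\times_\lambda V)\times B\times B\times(-1,1)$ into $H\times\Hy$.
\end{proof}

Our first goal is to show that equivalent models become homeomorphic after multiplication by $S$. Call a closed subspace $\Pi\subset H$ \emph{balanced} if it has infinite dimension and infinite codimension.

\begin{lemma}\label{lem:unknot}
Let $A,N$ be models, let $\Pi$ be balanced, and let $\alpha_0,\alpha_1:A\to N\times(\frac12B\cap\Pi)$ be homotopic embeddings. Then there is a homeomorphism $\psi$ of $N\times H$, equal to the identity off $N\times\frac34B$, such that $\psi\alpha_0=\alpha_1$.
\end{lemma}

\begin{proof}
Write $H=\Pi\oplus\Pi'\oplus\R$. Use the chart of $N$ to identify $N\times(B\cap\Pi)$ with a bounded open subset of Hilbert space, with coordinate $y$. Let $\alpha_r$ be the homotopy, extended to be constant for $r\le0$ and for $r\ge1$. For some controlled $\e$, the $\e$-neighborhood of its image lies in $N\times\frac35B$. Put $c=1/100$ and take an embedding $\gamma:A\to\Pi'$ with $\|\gamma\|\le c$. Let $\beta_r(a)=(\alpha_r(a),\gamma(a),cr)$.

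For $i=0,1$ extend $\alpha_i(a)\mapsto(\gamma(a),ci)$ to a controlled map $v_i$ into $\Pi'\oplus\R$ which has norm at most $2c$ and vanishes off the $\e$-neighborhood of $\alpha_i(A)$. Then
$$
(y,z)\mapsto\big(y,\ z+(1-\|z\|/4c)_+v_i(y)\big)
$$
is a homeomorphism, since the perturbation is $\frac12$-Lipschitz in $z$. It carries $\alpha_i$ to $\beta_i$.

Next extend $(\gamma(a),cr)\mapsto\alpha_r(a)$ to a controlled Hilbert space valued map $h$ on $\Pi'\oplus\R$. Use the coordinates $(y',u,r)$, where $y'=y-h(u,r)$. In these coordinates $\beta_i(a)=(0,\gamma(a),ci)$. Let $\varphi(y',u)\in[0,1]$ be a Lipschitz cutoff which equals $1$ on $\{0\}\times\gamma(A)$ and is supported in a small controlled neighborhood of this set. Replacing $r$ by $r+c\,\varphi(y',u)(1-|r|/4c)_+$ is a homeomorphism which carries $\beta_0$ to $\beta_1$. All three homeomorphisms are supported in $N\times\frac34B$.
\end{proof}

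A \emph{tube} in $W$ over a model $P$ is an open embedding $t:P\times B\to W$. Its \emph{core} is $t(\cdot,0)$. The next lemma is a form of Mazur's swindle. In Hilbert space the infinitely many summands can all have the same size, and this is what keeps the result controlled.

\begin{lemma}\label{lem:swindle}
Let $t:P\times B\to W$ be a tube in a complete length space. Let $C_1,C_2$ be balls such that $2C_1$ and $2C_2$ are disjoint subsets of $\frac12B$. Suppose that there is an open embedding
$$
j:W\setminus t(P\times\overline{C_1})\to P\times S
$$
with $jt=\id$ on $P\times C_2$. Then there is a homeomorphism $P\times S\to W$ which agrees with $t$ on $P\times C$ for some ball $C\subset C_2$.
\end{lemma}

\begin{proof}
Let $D_0=S\setminus\frac34B$ and $D_1=2\overline{C_1}$, and define
$$
U_0=W\setminus t(P\times\tfrac34B),\qquad U_1=(P\times S)\setminus j\big(W\setminus t(P\times D_1)\big).
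$$
By uniform openness, $t$ and $jt$ identify controlled neighborhoods of $P\times\partial D_0$ and $P\times\partial D_1$ with controlled neighborhoods of $\partial U_0$ and $\partial U_1$. So we can remove $P\times D_i$ from $P\times S$ and glue in $U_i$. Doing this for $i=0$ gives $W$. Doing it for both $i=0$ and $i=1$ gives a space which $j\cup\id_{U_1}$ maps onto $P\times S$, and this map is the identity on $P\times C_2$.

Use M\"obius coordinates in which the center of $C_2$ is $\infty$. Then $D_0,D_1$ are disjoint round balls inside the round ball $D=S\setminus\frac12C_2$. Let $e_0,e_1,\ldots$ be orthonormal, and let $E_i$ be the closed ball of radius $1/100$ about $e_i$. Form a set $W_\infty$ from $P\times S$ by replacing $P\times E_i$ by a copy of $U_0$ for all even $i$, and by a copy of $U_1$ for all odd $i$. The gluing uses the positive homothety of $D_0$ or $D_1$ onto $E_i$.

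For each $i$ there is a bi-Lipschitz homeomorphism $\sigma_i$ of $S$, with a controlled constant independent of $i$, which fixes $\infty$, maps $D$ into the $\frac1{10}$-neighborhood of $[e_i,e_{i+1}]$, and agrees near $D_0$ and $D_1$ with the two homotheties onto $E_i$ and $E_{i+1}$. To obtain it, shrink the balls radially, move them by cut off translations, and enlarge them radially. Conjugating $j\cup\id_{U_1}$ by $\sigma_i$ undoes the two replacements at $E_i$ and $E_{i+1}$, and changes nothing outside $P\times\sigma_i(D)$.

The sets $\sigma_i(D)$ with $i$ of a given parity are uniformly separated. Using all even $i$ at once gives a bijection $W_\infty\to P\times S$. Using all odd $i$ leaves only the replacement at $E_0$, and the resulting space is identified with $W$ by $\sigma_0$. Enlarge each copy of $U_0$ or $U_1$, and also their common complement, by the gluing collars. Both bijections restrict to open embeddings on these pieces, with common parameters. Every ball of small controlled radius in $P\times S$ or in $W$ lies in the image of one piece. Hence the composite bijection $P\times S\to W$ and its inverse are controlled. After precomposition with $\id\times\sigma_0$ it agrees with $t$ near $P\times\{\infty\}$.
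\end{proof}

A tube $t:P\times B\to N\times RB$ is \emph{flat} if $t(P\times(B\cap\Pi))\subset N\times\Pi'$ for some balanced subspaces $\Pi,\Pi'$.

\begin{proposition}\label{prop:flat}
Let $P,N$ be models and let $t:P\times B\to N\times RB$ be a flat tube. Suppose that the $N$-component $f$ of its core is an equivalence. Then there is a homeomorphism $P\times S\to N\times S$ which agrees with $t$ on $P\times C$ for some ball $C\subset B$.
\end{proposition}

\begin{proof}
We are free to compose $t$ with homeomorphisms of $N\times S$. Let $g$ be a homotopy inverse of $f$. Take balls $C_1,C_2$ as in Lemma~\ref{lem:swindle}, with centers $c_1,c_2\in\Pi$, and an embedding $\gamma:N\to\Pi$ of small norm. The maps
$$
\alpha_i(n)=t\big(g(n),c_i+\gamma(n)\big),\qquad i=1,2,
$$
form an embedding of $N\sqcup N$ into $N\times\Pi'$. Fix orthonormal $d_1,d_2\in\Pi'$. Since $fg$ is homotopic to the identity, Lemma~\ref{lem:unknot}, rescaled, allows us to assume that $\alpha_i(n)=(n,d_i)$. By uniform openness there are disjoint balls $D_i$, centered at $d_i$, with
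\begin{equation}\label{eq:engulf}
N\times D_i\subset t(P\times C_i),\qquad i=1,2.
\end{equation}

Let $\gamma'$ be an embedding of $P$ into a balanced subspace of $\Pi^\perp$, and put
$$
\beta(x)=\big(gf(x),\ c_2+\gamma(f(x))+\gamma'(x)\big).
$$
If $\|\gamma'\|$ is small then $t\beta(x)$ is close to $(f(x),d_2)$, so $t\beta(P)\subset N\times\frac14D_2$. The embedding $\beta$ is homotopic to $x\mapsto(x,c_2)$. By Lemma~\ref{lem:unknot} there is a homeomorphism $\psi$, supported in $P\times\frac34C_2$, with $\psi(x,c_2)=\beta(x)$. Replace $t$ by $t\psi=(t\psi t^{-1})t$. Then \eqref{eq:engulf} still holds, and $t(P\times C_2')\subset N\times\frac12D_2$ for some smaller ball $C_2'$ about $c_2$.

Let $\kappa:S\setminus\frac12\overline{D_1}\to D_2$ be an open embedding which is the identity on $\frac12D_2$. In M\"obius coordinates with $d_1=\infty$ one can take a radial compression. Now apply Lemma~\ref{lem:swindle} to $C_1$, $C_2'$ and $j=t^{-1}\circ(\id\times\kappa)$.
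\end{proof}

\begin{corollary}\label{cor:classify}
If $f:P\to N$ is an equivalence of models, then there is a homeomorphism $P\times S\to N\times S$ whose $N$-component is at controlled distance from $(x,z)\mapsto f(x)$. In particular, $S\times S$ is bi-Lipschitz homeomorphic to $S$.
\end{corollary}

\begin{proof}
Take $\iota_P$ bounded and $\e$ small. For $b_1,b_2\in B$ put
\begin{equation}\label{eq:klee}
t(x,b_1,b_2)=\Big(\iota_N^{-1}\big(\iota_N(f(x),0)+\e b_2\big),\ \iota_P(x,b_1)\Big)\in (N\times B)\times H .
\end{equation}
This is a tube, since $(x,b_1)$ is recovered from the last coordinate and then $b_2$ from the first. It is flat, as one sees by setting $b_2=0$. Apply Proposition~\ref{prop:flat}. The distance bound holds on $P\times C$, hence everywhere, since $S$ is a bounded length space. For the last assertion take $P=S$ and let $N$ be a point.
\end{proof}

We next show that, for the spaces which interest us, the factor $S$ can be removed.

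\begin{proposition}\label{prop:absorb}
Let $X=X'\oplus_p\ell_p$, where $1\le p\le2$. Let $s$ be a weight on $X$ such that $X_s$ is a model with parameters $(L,\theta)$. Suppose that the Lipschitz constant $\sigma$ of $s$ is small enough in terms of $p,L,\theta$. Then there is a homeomorphism $X_s\times S\to X_s$ at bounded distance from the projection. Its parameters and this distance depend only on $p,L,\theta$. It is bi-Lipschitz if $p=2$ and $\theta=1$.
\end{proposition}

\begin{proof}
All the constants below are chosen before $\sigma$. Thus $s$ is almost constant on each ball $B(x,Rs(x))$ that occurs, and on such a ball the metric of $W=X_s$ is comparable to $\|\cdot\|/s(x)$.

Let $A_0,A_1$ be the sets of even and odd positive integers. Let $(x_j)$ be the $\ell_p$-component of $x$, and let $x^i$ be its restriction to $A_i$. For $v\in\ell_p$ put $\tau_j(v)=\|(v_l)_{l>j}\|_p$. Define open sets
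$$
O_i(\lambda,R)=\Big\{x\in W:\ \big\|\big(x_j:\ j\in A_{1-i},\ \tau_j(x^i)\le\lambda s(x)\big)\big\|_p<Rs(x)\Big\}.
$$
If a point of $O_i(\lambda,R)$ is moved by at most $bs(x)$, it lands in $O_i(\lambda-b-1,R+b+1)$. It lands in $O_i(\lambda-1,R+b+1)$ if $x^i$ is unchanged. Moreover,
\begin{equation}\label{eq:cover}
W\setminus O_0(10,200)\subset O_1(199,11).
\end{equation}
Indeed, let $x\notin O_0(10,200)$ and let $j_0$ be the first odd index with $\tau_{j_0}(x^0)\le10s(x)$. Then $\tau_j(x^1)\ge200s(x)$ for $j<j_0$, so every even $j$ with $\tau_j(x^1)\le199s(x)$ exceeds $j_0$.

\emph{Step 1: splitting a factor $\ell_p$ off $O_i$.}
For $v\in\ell_p$ and $u>0$, put $m_0=1$, $m_k=\min\{|v_k|/u,1\}$ for $k\ge1$, and $c_k=(1-\tau_k(v)/u)_+$ for $k\ge0$. With the convention $0^0=1$, define
$$
\xi(v,u)=(m_kc_k)_{k\ge0},\qquad \xi^*(v,u)=\frac{(m_k^{p-1}c_k)_{k\ge0}}{\sum_km_k^pc_k^2}.
$$
The denominator is at least $2^{-p-2}$, as one sees by summing from the first $k$ with $\tau_k(v)\le u/2$. The sum of $m_k^p$ over $\{k:\tau_k(v)\le2u\}$ is at most $1+2^p$, and each $\tau_k$ is $1$-Lipschitz. It follows that $\xi\in\ell_p$ and $\xi^*\in\ell_p^*$ are bounded, and are controlled when $v$ and $u$ are measured in units of $u$. Their exponents are $1$ if $p=2$. Also $\langle\xi^*,\xi\rangle=1$.

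We need a scale $u\approx s(x)$ which will not change when we alter the tail of $x$. Let $\chi(r)=\min\{(r-1)_+,1\}$. For $x\in O_i(5,R)$ let $x^{[u]}$ be obtained by multiplying each $x_j$, $j\in A_{1-i}$, by $\chi(\tau_j(x^i)/u)$. On $[s(x)/2,2s(x)]$ the function $u\mapsto s(x^{[u]})$ is $O(\sigma R)$-Lipschitz and is within $\sigma Rs(x)$ of $s(x)$. So it has a unique fixed point $u=u(x)$, which is close to $s(x)$ and depends on $x$ in a Lipschitz way. If we change only the coordinates
\begin{equation}\label{eq:tail}
\{j\in A_{1-i}:\ \tau_j(x^i)<u\},
\end{equation}
by a bounded multiple of $s(x)$, then $x^{[u]}$ does not change. Hence $u(x)$ does not change either.

Fix injections $\nu_i:\Z_{\ge0}\times\Z_{\ge1}\to A_{1-i}$ with $\nu_i(k,l)>k$. Fix also an injection $\nu:\Z_{\ge0}\to A_1$ with $\nu(k)>k$, and arrange that $\nu$ and $\nu_0$ have disjoint ranges. Evaluate $\xi,\xi^*$ at $(x^i,u(x))$, and put
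$$
\Xi y=u\sum_{k,l}\xi_ky_le_{\nu_i(k,l)}\quad(y\in\ell_p),\qquad
z=z_i(x)=\Big(\frac1u\sum_k\xi_k^*x_{\nu_i(k,l)}\Big)_{l\ge1}\in\ell_p .
$$
Both formulas involve only the coordinates \eqref{eq:tail}. On these coordinates, and on the corresponding ones for nearby points, $x$ has norm at most $Rs(x)$. Hence $z_i$ is bounded and controlled. Adding $\Xi y$ to $x$ leaves $u,\xi,\xi^*$ unchanged and adds $y$ to $z$. Let $z\mapsto(z',z'')$ be a linear isometry of $\ell_p$ onto $\ell_p\oplus_p\ell_p$, with inverse $[\cdot,\cdot]$. Then
$$
J_i(x)=\big(x+\Xi(z'-z),\,z''\big),\qquad I_i(x,y)=x+\Xi\big([z,y]-z\big)
$$
are mutually inverse controlled maps. Thus, for each fixed $R$, the map $J_i$ is an open embedding of $O_i(7,R)$ into $W\times\ell_p$, and $I_i$ is an open embedding of $O_i(7,R)\times\{\|y\|<R\}$ into $W$. They move $x$ a bounded distance.

\emph{Step 2: a tube which covers the complement of $O_0(10,200)$.}
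Let $k_*=k_*(x)$ be the first $k\ge0$ with $\tau_k(x)<s(x)$, the tails now being those of the whole $\ell_p$-component. Let $\zeta(x)$ be the normalization of $\sum_k\xi_k(x,s(x))e_{\nu(k)}$. Define $g(x)$ by multiplying each $x_j$ by $\chi(\tau_{j-1}(x)/s(x))$ and then adding $20s(x)\zeta(x)$. The map $g$ is controlled and $\|g(x)-x\|\le22s(x)$. The part of $g(x)$ beyond the index $k_*$ is exactly $20s(x)\zeta(x)$, so $g(x)\in O_1(19,1)$.

By \eqref{eq:cover} there is a constant $R_1$ such that
$$
J_1\big(W\setminus O_0(10,200)\big)\subset A\times\{\|y\|<R_1\},\qquad A=O_1(198,R_1).
$$
For $r\in\R$ put
$$
f_r(x)=x+\min\big\{1,\max\{d_W(x,A),5r\}\big\}\,(g(x)-x).
$$
Then $f_0$ is the identity on $A$, and $f_r=g$ for $r\ge1/5$. Either $f_r(x)=g(x)$ or $d_W(x,A)<1$, so all the maps $f_r$ take values in $O_1(19,R_1+30)$. Let $\iota$ be a bounded chart of $W$. As in \eqref{eq:klee}, the formula
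$$
\kappa(x,r,b_1,b_2)=\big(x',\ b',\ \iota(x,b_1)-\iota(x',0),\ r\big),\qquad\text{where }\ \iota(x',b')=\iota(f_r(x),0)+\e b_2,
$$
defines a tube $W\times B\to W\times H$. For small $\e$ we have $d_W(x',f_r(x))<1$. For $x\in A$ we have $\kappa(x,0)=(x,0)$.

Let $C_1$ and $C'$ be the balls of radius $1/20$ about $(r,b_1,b_2)=0$ and $(3/10,0,0)$. By uniform openness, $\kappa(W\times C_1)\supset A\times\e'B$ for some $\e'>0$. Multiply the $H$-component of $\kappa$ by a large constant $\Lambda$, send it to $\ell_p$ by the inverse Mazur map, and then apply $I_1$. This gives a tube $t:W\times B\to W$, at bounded distance from the projection, such that
$$
t(W\times C_1)\supset W\setminus O_0(10,200).
$$

\emph{Step 3: the swindle.}
The map $J_0$ is defined off $t(W\times C_1)$. Regard it as a map into $W\times H$ by means of the Mazur map. We claim that the tube $J_0t|_{W\times C'}$ is flat.

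If $(r,b_1,0)\in C'$ then $t(x,r,b_1,0)=I_1(g(x),y)$. Since $r>1/4$, the norm of $y$ is as large as we wish when $\Lambda$ is large. For the point $g(x)$ and $i=1$, the coordinates \eqref{eq:tail} lie beyond $k_*$. So $z_1(g(x))=0$, and $I_1$ adds to $g(x)$ a vector of norm at least $10s(x)$ supported on even indices beyond $k_*$. For the resulting point and $i=0$, the coordinates \eqref{eq:tail} again lie beyond $k_*$. There the only nonzero odd coordinates are in the range of $\nu$. Hence $z_0=0$, and $J_0t(x,r,b_1,0)\in W\times\{0\}$. This proves the claim.

The $W$-component of the core of this tube is at bounded distance from the identity, so it is homotopic to the identity along segments. Proposition~\ref{prop:flat} gives a homeomorphism $\Phi$ of $W\times S$ which agrees with $J_0t$ on $W\times C_2$ for some ball $C_2\subset C'$. Apply Lemma~\ref{lem:swindle} with $j=\Phi^{-1}J_0$. The distance bound follows as in Corollary~\ref{cor:classify}.
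\end{proof}

Let $s$ be any weight on $H$ and let $0<b\le1$. Apply Lemma~\ref{lem:models}(b) and Proposition~\ref{prop:absorb} to the weight $\sigma bs$, and rescale. We obtain a bi-Lipschitz homeomorphism
\begin{equation}\label{eq:absorbH}
H_s\times bS\to H_s
\end{equation}
with an absolute constant, at distance $O(b)$ from the projection.

\medskip

We now turn to conformal deformations. A \emph{tree of spaces} $T$ is a countable tree with a space $V$ at each vertex, a space $E$ at each edge, and Lipschitz \emph{attaching maps} from each edge space to its two vertex spaces. All constants are uniform over the tree. Gluing the cylinders $E\times[-1,1]$ to the vertex spaces gives a length space $|T|$. A map on $|T|$ is $L$-Lipschitz as soon as it is $L$-Lipschitz on each piece.

Up to Lipschitz equivalence, $|T|$ does not change under the following operations.
\begin{itemize}
\item Replace vertex or edge spaces by Lipschitz equivalent ones.
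\item Change the attaching maps of a family of edges by Lipschitz homotopies in the union of the remaining pieces.
\item Delete a family of leaves at which the attaching maps are identities, together with their edges.
\end{itemize}
These are the usual gluing theorems for homotopy equivalences~\cite[Section 7.5]{Bro}. Their proofs only compose, concatenate and piecewise linearly reparametrize a bounded number of homotopies, so they give polynomial bounds.

\begin{lemma}\label{lem:tree}
Let $T$ be a tree of Lipschitz models. Then there is a Lipschitz model $P(T)$, Lipschitz equivalent to $|T|$, which is obtained as follows. For each vertex space $V$, take a tube in $V\times S$ over the disjoint union of the adjacent edge spaces, whose $V$-component is within $1/2$ of the attaching maps. Remove the sets $E\times\frac12B$ from these tubes, and join the two resulting copies of each $E\times S$ by a neck $E\times S\times[-1,1]$.
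\end{lemma}

\begin{proof}
Color the vertices alternately by $\pm$. Let $V_\pm$ and $E$ be the disjoint unions of the vertex spaces of each color and of the edge spaces, and let $f_\pm:E\to V_\pm$ be the attaching maps. Rescale the charts so that $\iota_\pm:V_\pm\times2B\to B$ and $\iota_E:E\times2B\to\frac18B$. Let $F_r:E\to H$ equal $\iota_\pm(f_\pm(\cdot),0)$ for $\pm r\ge1$, and be affine in $r$ in between. On open subsets of $H\oplus H\oplus\R$ define
\begin{align*}
\phi_\pm\big(\iota_\pm(v,b),u,r\big)&=\max\{\|(b,u)\|,\ |r\mp3|\},\\
\phi_E\big(F_r(e)+\e b_2,\iota_E(e,b_1),r\big)&=\|(b_1,b_2)\|\qquad(|r|<3,\ \|(b_1,b_2)\|<2),
\end{align*}
and let these functions be $\infty$ elsewhere. For small $\e$, the part of the domain of $\phi_E$ with $\pm r\ge1$ lies in the domain of $\phi_\pm$, and $\|(b,u)\|<1/4$ there.

Let $\phi=\min\{\phi_+,\phi_-,\phi_E\}$ and $P(T)=\{\phi=1\}$. The set $\{\phi_\pm=1\}$ is bi-Lipschitz to $V_\pm\times S$, and it meets the domain of $\phi_E$ in a tube of the form \eqref{eq:klee}, at $r=\pm2$. So $P(T)$ has the stated form.

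Let $\omega$ be a Lipschitz function which equals $1$ on $[\frac34,\frac54]$ and vanishes off $[\frac12,\frac32]$. On $\{|\phi-1|<\frac14\}$ let each of the quantities $q=|r\mp3|$, $\|(b,u)\|$ and $\|(b_1,b_2)\|$ move radially by $\dot q=\omega(q)$, the second one only where $\phi_\pm<\frac32$. The first motion takes place where $F_r$ does not depend on $r$, and the other two have disjoint supports. So they commute and define a Lipschitz local flow, along which $\phi$ increases at unit speed. This flow gives an open embedding $P(T)\times(-\frac18,\frac18)\to H$ of exponent $1$. In particular $P(T)$ is a Lipschitz neighborhood retract, so its length metric is comparable at small distances to the ambient metric. Thus $P(T)$ is a Lipschitz model.

Finally, the retraction $\overline B\to S$ shows that removing the sets $E\times\frac12B$ does not change the Lipschitz homotopy type of $V\times S$. Since $S$ is Lipschitz contractible, $P(T)$ is Lipschitz equivalent to $|T|$.
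\end{proof}

In the next two statements $K$ is large. The bounds $K^{o(1)}$ depend only on $K$ and on the constants of the given models, which are fixed. Put
$$
n=\lfloor\sqrt{\log K}\rfloor,\qquad k=K^{1/n},\qquad b_j=k^{-j},\qquad \Sigma=b_1S\times\cdots\times b_nS .
$$
Both $k$ and $(\log K)^{Cn}$ are $K^{o(1)}$, and $k$ grows faster than every power of $\log K$.

Magnifying $V\times S$ by $K$ gives $KV\times KS$, and the large sphere cannot be contracted cheaply. The following lemma provides a conformal deformation which, up to equivalence, magnifies only $V$. Fix a Lipschitz function $h:S\to[0,1]$ which is a nondecreasing function of the height, vanishes at the south pole, and equals $1$ on the northern hemisphere.

\begin{lemma}\label{lem:vertex}
Let $V$ be a Lipschitz model. Put $Q=S\times_{K^h}V$ and $Q^+=Q\times S\times S\times\Sigma$, and identify $KV$ with the fiber of $Q$ over the north pole. Then $Q$ is a Lipschitz model and the projection $Q\to V$ is a Lipschitz equivalence. Moreover, there is a Lipschitz function $w:Q^+\to[1/K,1]$, equal to $1$ over the $1$-neighborhood of $KV$ in $Q$, such that the inclusion $KV\to Q^+_w$ (with the other coordinates fixed) is a Lipschitz equivalence. All the constants are $K^{o(1)}$.
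\end{lemma}

\begin{proof}
The sphere has a Lipschitz contraction to either pole along which the height is monotone. Indeed, apply a contraction of the equator to all the parallels simultaneously, and then slide along the remaining meridian. Contracting to the south pole does not increase $K^h$, so it shows that $Q\to V$ is an equivalence. By Lemma~\ref{lem:models}(c), $Q$ is a model.

Let $\Theta_0=S\times S\times S$ and $\Theta_j=\Theta_{j-1}\times b_jS\times b_jS$. Let $z_j\in S$ be the first coordinate in the $j$th block. Put
$$
w_j=\max_{0\le i\le j}b_iK^{h(z_i)-1}\in[1/K,1],\qquad P_j=\Theta_j\times_{Kw_j}V .
$$
Then $P_0=Q\times S\times S$. For $j\ge1$ write $P_j=P_j'\times b_jS$, splitting off the last sphere. The function $\log w_j$ is $O(b_j^{-1}\log K)$-Lipschitz. So by Lemma~\ref{lem:models}(c), $b_j^{-1}P_j'$ and $b_j^{-1}P_{j-1}$ are Lipschitz models with constant $(\log K)^C$. The projection from the first to the second is an equivalence with an absolute constant. To see this, contract $z_j$ to the south pole, where $w_j=w_{j-1}$.

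Corollary~\ref{cor:classify} gives a $(\log K)^C$-bi-Lipschitz homeomorphism $P_{j-1}\times b_jS\to P_j$ which moves the $P_{j-1}$-coordinate by at most $b_j(\log K)^C$. Composing these maps, we get a $K^{o(1)}$-bi-Lipschitz homeomorphism $\Phi:Q^+\to P_n$ which moves the $Q$-coordinate by $o(1)$. Put $w=w_n\circ\Phi$. The function $w_n$ is $O(\log K)$-Lipschitz, and it equals $1$ when $z_0$ is in the northern hemisphere. So $w$ is $K^{o(1)}$-Lipschitz and equals $1$ where required. Now
$$
(P_n)_{w_n}=(\Theta_n)_{w_n}\times KV .
$$
Contract the blocks of $\Theta_n$ to their north poles, in the order $j=n,n-1,\ldots,0$. At each time this is an $O(1)$-Lipschitz map of $\Theta_n$ which does not decrease $w_n$, so it is $O(1)$-Lipschitz on $(\Theta_n)_{w_n}$. While the $j$th block moves we have $w_n\ge b_j/k$. For $j<n$ this is because $z_{j+1}$ is already at the north pole, and for $j=n$ it is because $b_n=1/K$. Thus the whole contraction has Lipschitz constant $O(nk)$.

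Hence $\Phi$ followed by the projection is an equivalence $Q_w^+\to KV$. Its composition with the inclusion of $KV$ is within $o(1)$ of the identity, and so is homotopic to it.
\end{proof}

We can now reduce distortion.

\begin{proposition}\label{prop:reduce}
Let $M$ be a Lipschitz model, and let $\delta>0$ be small in terms of its constant. Let $s$ be a weight on $H$ and put $N=H_s$. Suppose that $f:M\to N$ and $g:N\to M$ are $K$-Lipschitz, that $fg$ and $gf$ are within $\delta$ of the identities, and that $f$ is within $\delta$ of a $(\log K)$-Lipschitz map $f_0$. Then there are a weight $s'$ with $s/\Delta\le s'\le s$ and a Lipschitz equivalence $M\to H_{s'}$, with constant $K^{o(1)}$, which is within $\Delta$ of $f$ in the metric of $N$. Here $\Delta$ depends only on $K$ and on the constant of $M$.
\end{proposition}

\begin{proof}
In this proof equivalences are Lipschitz with constant $K^{o(1)}$, and $\Delta$ may increase from line to line. Consider trees $T$ of Lipschitz models, with constants $K^{o(1)}$, which have a distinguished vertex with space $M$. Say that $T$ is \emph{realized} if, for some weight $s'$ with $s/\Delta\le s'\le s$, there is an equivalence $|T|\to H_{s'}$ whose restriction to $M$ is within $\Delta$ of $f$ in $N$. We must show that the tree with one vertex is realized.

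Suppose that $T$ is realized. By Lemma~\ref{lem:tree}, Corollary~\ref{cor:classify} and at most $n+1$ applications of \eqref{eq:absorbH}, there is a $K^{o(1)}$-bi-Lipschitz homeomorphism $\Phi:W\to H_{s'}$, where $W$ is either $P(T)\times S$ or $P(T)\times S\times\Sigma$. Over the distinguished vertex it is within $\Delta$ of $f$. Let $w:W\to[1/K,1]$ be $K^{o(1)}$-Lipschitz. For a suitable $c=K^{-o(1)}$ the function $s''=c\,s'\cdot(w\circ\Phi^{-1})$ has local Lipschitz constant at most $1$. So it is a weight, and $\Phi:W_w\to H_{s''}$ is $K^{o(1)}$-bi-Lipschitz. This shows that the following two moves take realized trees to realized trees.

\emph{Edge move.} For any family of edges, replace $E$ by $K(E\times S)$, and compose the attaching maps with the projection to $E$.

To justify this move take $W=P(T)\times S$. Put $w=\max\{|r|,1/K\}$ on the chosen necks $E\times S\times S\times[-1,1]$, where $r$ is the last coordinate, and put $w=1$ elsewhere. In $W_w$ the part $|r|\le1/K$ of a neck is $K(E\times S\times S)\times[-1,1]$. The two remaining parts deformation retract onto $|r|=1$ by $1$-Lipschitz maps, along paths of length at most $\log K$. Count these parts with the vertices, and recall that $S\times S$ is bi-Lipschitz to $S$.

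\emph{Vertex move.} Take a family of undistinguished vertices whose spaces $V$ have model constants independent of $K$. Suppose that the attaching maps at these vertices are lifted to $K^{o(1)}$-Lipschitz maps into $K(V\times S)$. Replace $V$ by $K(V\times S)$ and the attaching maps by the lifts.

To justify this move apply Lemma~\ref{lem:vertex} to $V\times S$. First replace $V$ by the equivalent space $Q$, attaching the edges to $K(V\times S)\subset Q$ by the lifts. For this tree take $W=P(T)\times S\times\Sigma$. Its piece at the vertex is $Q^+$ with some tubes removed, and the function $w$ of Lemma~\ref{lem:vertex} equals $1$ near these tubes. Extend $w$ by $1$ to the rest of $W$. In $W_w$ the piece is equivalent to $Q_w^+$, hence to $K(V\times S)$. The attaching maps are homotopic to the lifts, by contracting the factors $S\times S\times\Sigma$ inside the region where $w=1$.

\medskip

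Put $M_0=M$ and $M_{i+1}=K(M_i\times S)$, and define $N_i$ in the same way. We say that these spaces have \emph{type} $M$ or $N$ and \emph{level} $i$. Only boundedly many levels will occur, so their model constants are independent of $K$ by Lemma~\ref{lem:models}(c).

Start with a star whose center $o$ has space $N$. It has leaves $u_0,u_1,\ldots$ with space $M$, and leaves $v_0,v_1,\ldots$ with space $N$. The distinguished vertex is $u_0$. Each edge has the same space as its leaf. The edges $ou_i$ are attached to $o$ by $f_0$, and all the other attaching maps are identities. This tree collapses to $N$, so it is realized. Apply the edge move to all the edges. As maps on $M_1$, both $f_0$ and $f$ are $1$-Lipschitz, and they are $\delta$-close. So we may replace $f_0$ by $f$.

From now on all the edges of one type have the same level. An edge is attached to a vertex of level $0$ by the projection to level $0$, followed by $f$ or $g$ if their types differ. Suppose that two edges of different types meet at a vertex, and that the first has the higher level. We claim that its end can be slid along the second edge, to the other endpoint of that edge.

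Say the edge spaces are $N_{i'}$ and $M_i$, where $i'>i\ge1$. The composition
$$
N_{i'}\longrightarrow N\overset{g}{\longrightarrow}M\longrightarrow M_i,
$$
in which the last map fixes the sphere coordinates, has Lipschitz constant at most $K^{-i'}\cdot K\cdot K^i\le1$. Follow it by either attaching map of $M_i$. At a vertex of type $M$ we get the prescribed attaching map of $N_{i'}$. At a vertex of type $N$ we get the projection followed by $fg$. This map is $1$-Lipschitz and $\delta$-close to the prescribed one. So the two prescribed maps are homotopic through the cylinder on $M_i$, with a bounded constant. The other case is symmetric, and the claim follows.

By edge moves we can give either type the higher level. Hence we can exchange the types of two edges $ou$ and $ov$ of the star by three slides:
$$
\begin{array}{l|ccccccc}
\text{edge of type }M& ou&&ou&&ov&&ov\\[-1ex]
&&\to&&\to&&\to&\\[-1ex]
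\text{edge of type }N& ov&&uv&&uv&&ou
\end{array}
$$
Do this simultaneously for all the pairs $(u,v)=(u_i,v_i)$, $i\ge0$. Then every edge has the type opposite to that of its leaf. Do it again for all the pairs $(u,v)=(v_i,u_{i+1})$, $i\ge0$. Now every edge has the type of its leaf, except for $ou_0$, which has type $N$.

Use vertex moves to raise every leaf other than $u_0$ to the level of its edge. The attaching maps at these leaves become identities, so we can delete them. What remains is a single edge of type $N$ joining $u_0$ to $o$. Since $o$ also has type $N$, we can raise it to the level of this edge and delete it. Only $u_0$ is left. The number of moves was bounded by an absolute constant, so the final constants are $K^{o(1)}$.
\end{proof}

From now on $X=L_p(\mu)$ is as in Theorem~\ref{thm:main}, with $p<2$, and implied constants depend only on $p$. A sequence of disjointly supported unit vectors spans a $1$-complemented copy of $\ell_p$. So Proposition~\ref{prop:absorb} applies to $X$, after passing to an equivalent norm. Write $X_{(a)}$ for $X_s$ with $s(x)=a\|x\|$.

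\begin{lemma}\label{lem:Lp}
There is $a_0>0$ such that for $0<a\le a_0$ the space $X_{(a)}$ is a model and is homeomorphic to a Lipschitz model $M_a$. All the parameters are independent of $a$.
\end{lemma}

\begin{proof}
Let $\alpha=p/2$. We use the following result of Romney and Vellis~\cite[Section 4]{RV}. There are $d\ge2$, $\lambda\ge1$ and a quasisymmetric bijection $\Psi$ of $\R^d=\R\times\R^{d-1}$ such that, for every $v=(x,y)$ with $y\ne0$, the map $|y|^{1-\alpha}\Psi$ is $\lambda$-bi-Lipschitz on $B(v,|y|/2)$. (Their parameter is $1/\alpha-1$. The construction is given for rational values, with constants uniform on compact subintervals of $[m,m+1)$, $m\in\Z_{\ge0}$, and the other values follow by the Arzel\`a--Ascoli theorem.) Normalize $\Psi(0)=0$. Then
\begin{equation}\label{eq:Psi}
|\Psi(v)-\Psi(v')|\asymp|v-v'|\,\big(|v-v'|+|y|\big)^{\alpha-1}.
\end{equation}
If $|v-v'|<|y|/2$ this is immediate. Otherwise use quasisymmetry to compare $v,v'$ with one of the above balls, of radius $\asymp|v-v'|$ and at distance $\lesssim|v-v'|$ from $v$.

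Let $Y=L_p(\mu;\R^{d-1})$. Applied pointwise, $\Psi$ maps $X\oplus Y$ bijectively onto $L_2(\mu;\R^d)$, which we identify with $H$. By \eqref{eq:Psi} and H\"older's inequality, with $\frac1p=\frac12+\frac{1-\alpha}p$, we have $\|\Psi v\|\asymp\|v\|^\alpha$ and
$$
\|\Psi v-\Psi v'\|\lesssim\|v-v'\|^\alpha,\qquad
\|v-v'\|\lesssim\|\Psi v-\Psi v'\|\,\big(\|v-v'\|+\|y\|\big)^{1-\alpha}.
$$
Let $s=a^\alpha\|\cdot\|$ on $H$. These estimates show that $J(x,y)=\Psi(x,a\|x\|y)$ is an open embedding of $X_{(a)}\times\{\|y\|<3\}$ into $H_s$, and that $J^{-1}$ has exponent $1$. Using the Mazur map on $Y$, we see that $X_{(a)}$ is a model.

Let $M_a=J(X_{(a)}\times\{\|y\|=1\})\subset H_s$. For $|r|\le1$ put $\psi_r(\Psi(x,y))=\Psi(x,e^ry)$. By \eqref{eq:Psi}, the maps $\psi_r$ are uniformly bi-Lipschitz on $H$, and $\|\psi_r\Psi v-\psi_{r'}\Psi v\|\lesssim|r-r'|\,\|y\|^\alpha$. The time $r$ is recovered from $\psi_r(m)$, $m\in M_a$, by means of $J^{-1}$. Hence $(m,r)\mapsto\psi_r(m)$ is an open embedding $M_a\times(-1,1)\to H_s$ of exponent $1$. As in Lemma~\ref{lem:tree}, $M_a$ with its length metric is a Lipschitz model. It is homeomorphic to $X_{(a)}\times S$. For small $a$ it is therefore homeomorphic to $X_{(a)}$, by Proposition~\ref{prop:absorb}.
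\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first note that a map with parameters $(L,\theta)$, between Lipschitz models with fixed constants, is within $\delta$ of a $(CL/\delta)^{C(\theta)}$-Lipschitz map. Indeed, read the map in bounded charts and restrict it to a maximal $r$-separated set, where it is $CLr^{\theta-1}$-Lipschitz. A Lipschitz extension of the restriction differs from the map by $O(Lr^\theta)$, and can be projected back to the model.

We will find constants $\theta,L,\e,\Delta$, weights $s_m$ on $H$, and homeomorphisms
$$
F_m:X_{(\e^ma_0)}\to H_{s_m},\qquad m=0,1,2,\ldots,
$$
such that $F_m$ and $F_m^{-1}$ have parameters $(L,\theta)$, and
\begin{equation}\label{eq:step}
s_m/\Delta\le s_{m+1}\le s_m/2,\qquad d_m(F_{m+1}(x),F_m(x))\le\Delta .
\end{equation}
Here $d_m$ is the metric of $H_{s_m}$. Let $s_0=\|\cdot\|$, and let $F_0$ be the positively homogeneous extension of the Mazur map between the unit spheres. This is admissible if $\theta$ is small and $L$ is large.

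Suppose that $F_m$ is given. Put $\e=(2L)^{-1/\theta}$, $a=\e^{m+1}a_0$, $M=M_a$ and $N=H_{s_m/2}$. Identify $M$ with $X_{(a)}$ by Lemma~\ref{lem:Lp}. By the choice of $\e$, the map $F_m:M\to N$ has parameters independent of $L$. Its inverse has constant $L^C$ and an exponent independent of $L$. Approximate $F_m$ within $\delta/2$ by a map $f_0$ whose Lipschitz constant is independent of $L$. Approximate $F_m$ and $F_m^{-1}$, within a sufficiently high power of $1/L$, by Lipschitz maps $f$ and $g$. For large $L$ the hypotheses of Proposition~\ref{prop:reduce} then hold with $K=L^C$, where $C$ depends only on $p$ and $\theta$.

The proposition gives a weight $s_{m+1}\le s_m/2$ and an equivalence $M\to H_{s_{m+1}}$. Let $F_{m+1}$ be the composition
$$
X_{(a)}\to X_{(a)}\times S\to M\times S\to H_{s_{m+1}}\times S\to H_{s_{m+1}}
$$
of the homeomorphisms given by Proposition~\ref{prop:absorb}, Lemma~\ref{lem:Lp}, Corollary~\ref{cor:classify} and \eqref{eq:absorbH}. The distance bounds in these statements give \eqref{eq:step}, with $\Delta$ independent of $m$. The last two maps are bi-Lipschitz, so the exponents of $F_{m+1}^{\pm1}$ depend only on $p$. We fix $\theta$ below them. The constants of $F_{m+1}^{\pm1}$ are $K^{o(1)}=L^{o(1)}$, which is at most $L$ once $L$ is fixed large enough. This closes the induction.

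Since $d_{m+1}\ge2d_m$, the maps $F_m$ converge to a map $F$ with $d_m(F,F_m)\le2\Delta$. Let $\rho_m=\e^{-m}\rho_0$ be the metric of $X_{(\e^ma_0)}$. Controlled maps are Lipschitz for large distances, so there is a constant $A$ such that for all $m\ge0$ and all $x,y\ne0$,
\begin{equation}\label{eq:qi}
d_m(Fx,Fy)\le A\big(1+\rho_m(x,y)\big),\qquad \rho_m(x,y)\le A\big(1+d_m(Fx,Fy)\big).
\end{equation}
By \eqref{eq:step} and \eqref{eq:qi}, $F$ is injective, and $F$ and $F^{-1}$ are uniformly continuous for the complete metrics $\rho_0$ and $d_0$. So the image of $F$ is closed. It is also dense, because every $F_m$ is onto. Setting $F(0)=0$, we get a bijection $F:X\to H$. Since $d_0(F,F_0)\le2\Delta$, we have $\|Fx\|\asymp\|x\|$.

It remains to check quasisymmetry. Fix $x\ne0$. Put $\lambda_m=s_m(Fx)$ for $m\ge0$ and $\lambda_m=\e^m\|Fx\|$ for $m<0$. We claim that for every $m\in\Z$,
\begin{equation}\label{eq:scale}
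\e^{m+1}<\frac{\|x-y\|}{\|x\|}\le\e^m\quad\Longrightarrow\quad\|Fx-Fy\|\asymp\lambda_m .
\end{equation}
Since $s_j$ is $1$-Lipschitz, we have $\|u-v\|\le(e^{d_j(u,v)}-1)s_j(u)$, and $\|u-v\|\ge s_j(u)/2$ whenever $d_j(u,v)\ge1$. Fix a large integer $l$. If $m\ge1$, then $\rho_{m+l}(x,y)$ lies between $2A$ and a constant. By \eqref{eq:qi}, $d_{m+l}(Fx,Fy)$ lies between $1$ and a constant, so $\|Fx-Fy\|\asymp\lambda_{m+l}\asymp\lambda_m$.

If $m\le0$ then $\lambda_m\asymp\|x-y\|$. The upper bound in \eqref{eq:scale} follows from $\|F(\cdot)\|\asymp\|\cdot\|$, and so does the lower bound if $\|y\|/\|x\|$ is very large or very small. In the remaining case $\rho_l(x,y)\ge2A$, so $\|Fx-Fy\|\ge\lambda_l/2\asymp\|x\|\asymp\|x-y\|$. This proves \eqref{eq:scale}.

All the ratios $\lambda_{m+1}/\lambda_m$ lie between $\min\{\e,1/\Delta\}$ and $1/2$. Hence \eqref{eq:scale} gives constants $C,\beta>0$ such that
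$$
\frac{\|Fx-Fy\|}{\|Fx-Fz\|}\le C\max\{t^\beta,t^{1/\beta}\},\qquad t=\frac{\|x-y\|}{\|x-z\|}.
$$
For $x=0$ the same inequality follows from $\|F(\cdot)\|\asymp\|\cdot\|$.
\end{proof}

Together with Naor's theorem, this answers V\"ais\"al\"a's question for all finite exponents.

\begin{corollary}
Let $1\le p,q<\infty$, let $X$ be $L_p$ or $\ell_p$, and let $Y$ be $L_q$ or $\ell_q$. Then $X$ and $Y$ are quasisymmetrically equivalent whenever $p,q\le2$. They are not equivalent if $p\ne q$ and $\max\{p,q\}>2$.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:main}. For the second, let $p>\max\{q,2\}$. By Theorem~\ref{thm:main} we may assume that $q\ge2$, so that $Y$ has type $2$ and cotype $q$. By~\cite[Theorem 1]{Naor}, a Banach space which embeds quasisymmetrically into a space of non-trivial type and cotype $q$ has cotype $q'$ for every $q'>q$. But $X$ has no cotype smaller than $p$.
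\end{proof}

\end{document}
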